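\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dl}{dl}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[A sum of two nilpotent Lie rings is solvable up to bounded torsion]
{A Lie ring that is a sum of two nilpotent subrings is solvable up to bounded torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Kegel \cite{Ke} proved that an associative ring which is a sum of two nilpotent
subrings is nilpotent. His question of 1963, whether a Lie ring with such a
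decomposition must be solvable, has been settled for finite-dimensional algebras over
a field. The answer is positive in characteristic zero (Goto \cite{Go}). Following
Kostrikin's work \cite{Ko}, it was shown to be positive in characteristic $p>5$ by
Zusmanovich \cite{Z1}, and for all $p>2$ by Panyukov \cite{Pa}. For $p=2$ it is
negative (Petravchuk \cite{P1}). In this note we take up the question with no
finiteness assumption at all.

\begin{theorem}\label{th-1}
For every $c\ge 1$ there are positive integers $d=d(c)$ and $e=e(c)$ with the
following property: if a Lie ring $L$ is a sum of two subrings nilpotent of class at
most $c$, then $eL^{(d)}=0$. In particular, over a field of characteristic zero, or of
characteristic not dividing $e$, a Lie algebra of any dimension with such a
decomposition is solvable of derived length at most $d$.
\end{theorem}

When one summand is abelian, we can treat all odd characteristics and give an explicit
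bound.

\begin{theorem}\label{th-2}
Let $L$ be a Lie algebra over a commutative ring containing $1/2$. If $L$ is a sum of
an abelian subalgebra and a subalgebra nilpotent of class at most $c$, where $c\ge1$,
then $L$ is solvable of derived length at most $11c^4$.
\end{theorem}

In arbitrary dimension, solvability was known for two abelian summands, by It\^o's
argument \cite{It}, and for an abelian summand and a summand of class $2$ in
characteristic $\ne2$, where Petravchuk obtained the bound $10$ (see
\cite[Proposition 7.1]{Bu}). Other results, such as \cite{P2}, impose finiteness
conditions on the summands. In general it was not even known whether $L$ satisfies a
nontrivial identity \cite[Question 4]{Z2}. To our knowledge, a bound on the derived
length in terms of the classes is new also for finite-dimensional algebras of
characteristic zero; this problem is discussed in \cite{Bu}. The five-dimensional
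algebra of \cite{P1} is a nonsolvable sum of an abelian subalgebra and a subalgebra of
class $2$. So $1/2$ is needed in Theorem \ref{th-2}, and $e(c)$ is even for $c\ge2$.

Apart from standard algebra, we rely only on Kreknin's theorem \cite{Kr}: a
$\ZZ/n\ZZ$-graded Lie ring with trivial zero component is solvable. The key identity,
Lemma \ref{l-identity}, is an ungraded relative of the selective nilpotency condition
of \cite{KMS}. The induction in Lemma \ref{l-both} is modelled on Kegel's argument for
associative rings. The use of ultraproducts for this problem was suggested in
\cite{Z2}; we use reduced products.

The action of a Lie algebra on a module, including the adjoint one, is written by
juxtaposition, and we put
$$
\rho_n(x_1,\dots,x_n)=x_n\cdots x_2x_1=[x_n,[\dots,[x_2,x_1]\dots]] .
$$
By $\delta_d$ we denote the commutator in $2^d$ variables whose values span $L^{(d)}$,
and by $I_B$ the augmentation ideal of the enveloping algebra $U(B)$. If $L=A+B$, then
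$U(L)=U(B)U(A)$.

We begin with Theorem \ref{th-1}. Until the last paragraph of its proof, $L=A+B$ is a
Lie algebra over $\QQ$, and $A$, $B$ are subalgebras nilpotent of class at most $c$.
The aim is to show that $L$ is solvable.

\begin{lemma}\label{l-polar}
If $V$ is a $B$-module and $b^NV=0$ for all $b\in B$, then $I_B^{cN}V=0$.
\end{lemma}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem for a free Lie algebra, a product of $cN$
elements of $B$ is a linear combination of symmetrized products of commutators in
these elements, of total length $cN$. Commutators of length greater than $c$ vanish,
so each remaining product has at least $N$ factors. A symmetrized product of $j$
elements of $B$ is a linear combination of $j$th powers of elements of $B$.
\end{proof}

Let $F$ be a multilinear map on $L^n$, let $P\in\QQ[\xi_1,\dots,\xi_n]$, and let
$b\in B$. Write $P(b)$ for the operator on $L^{\otimes n}$ obtained by letting $\xi_i$
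act as $\ad b$ on the $i$th factor. We say that $P$ \emph{$b$-annihilates} $F$ if
$F\circ P(b)=0$. The polynomials which $b$-annihilate $F$ for all $b\in B$ form an
ideal $\Ann F$, whose set of zeros in $\mathbb C^n$ is denoted by $\supp F$. By the
Nullstellensatz, a rational polynomial vanishing on $\supp F$ has a power in $\Ann F$.
We use three evident rules.
\begin{enumerate}
\item[(a)] If $P$ and $P'$ $b$-annihilate $F$ and $F'$, then $PP'$ $b$-annihilates
$F+F'$. Hence $\supp(F+F')\subseteq\supp F\cup\supp F'$.
\item[(b)] If $P$ $b$-annihilates $F$, it $b$-annihilates the commutator of $F$ with
any further arguments.
\item[(c)] If $P$ $b$-annihilates $F$, and a commutator in new arguments is
substituted for the $i$th argument, then the resulting map is $b$-annihilated by $P$
with $\xi_i$ replaced by the sum of the new variables.
\end{enumerate}
For $T\subseteq\{1,\dots,n\}$ put $\xi_T=\sum_{i\in T}\xi_i$, and let
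$\Delta_n=\prod_{T\ne\varnothing}\xi_T$.

\begin{lemma}\label{l-identity}\hfill
\begin{enumerate}
\item A power of $\Delta_{c+1}$ lies in $\Ann\rho_{c+1}$.
\item For $k=2c+1$, a power of $\Delta_k$ lies in the annihilator of the map
$(y_1,\dots,y_k)\mapsto\ad y_k\cdots\ad y_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $n=c+1$. Fix $b\in B$ and $x_1,\dots,x_n\in L$, and let $D=\ad b$. For all $i$
and all $r\ge0$ choose $b_{i,r}\in B$ with $D^rx_i-b_{i,r}\in A$. For each
$T\subseteq\{1,\dots,n\}$ define a linear map $f_T:\QQ[\zeta,\xi_1,\dots,\xi_n]\to L$
by
$$
f_T(\zeta^s\xi_1^{r_1}\cdots\xi_n^{r_n})=D^s\rho_n(v_1,\dots,v_n),\qquad
v_i=\begin{cases}b_{i,r_i},&i\in T,\\ D^{r_i}x_i,&i\notin T.\end{cases}
$$
As $\rho_n$ vanishes on $A^n$, we have $\sum_T(-1)^{|T|}f_T=0$.

Let $T\ne\varnothing$, and let $T'$ be its complement. By the Leibniz rule,
multiplying the monomial by $(\zeta-\xi_{T'})^N$ has the effect of applying
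$\xi_T^N(b)$ to $v_1\otimes\dots\otimes v_n$. Since $D^cB=0$, the result is zero for
$N=nc$. So $f_T$ vanishes on the ideal generated by $(\zeta-\xi_{T'})^{nc}$.
Consequently $f_\varnothing$ vanishes on the product of these polynomials over all
$T\ne\varnothing$. But in $f_\varnothing$ the variable $\zeta$ acts as
$\xi_1+\dots+\xi_n$, so that $\zeta-\xi_{T'}$ acts as $\xi_T$. Thus
$\rho_n\circ\Delta_n^{nc}(b)=0$.

(2) Let $(\xi,\eta_1,\dots,\eta_k)$ be a point in the support of $y_k\cdots y_1x$, and
suppose that $\Delta_k(\eta)\ne0$. Applying (1) and (b) to $y_c\cdots y_1x$, we get
$\xi+\eta_T=0$ for some $T\subseteq\{1,\dots,c\}$. Applying (1) and (c) to
$y_k\cdots y_{c+2}(y_{c+1}\cdots y_1x)$, we get
$\xi+\eta_1+\dots+\eta_{c+1}+\eta_{T'}=0$ for some $T'\subseteq\{c+2,\dots,k\}$. The
difference of these equalities contradicts $\Delta_k(\eta)\ne0$. So $\Delta_k(\eta)$
vanishes on the support.
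\end{proof}

The next lemma transfers information from one element of $B$ to another.

\begin{lemma}\label{l-perturb}
Suppose that $\xi_n^NQ\in\Ann F$, and let $b,b'\in B$. Then a power of $Q$
$b$-annihilates the map $F(x_1,\dots,x_{n-1},(\ad b')^Nx_n)$.
\end{lemma}

\begin{proof}
Let $E$ be the algebra of operators on $L^{\otimes n}$ generated by the action of $B$
on the separate factors. For $t\in\QQ$ write
$$
F\circ\xi_n^N(b+tb')=\sum_it^iF_i,\qquad Q(b+tb')=\sum_it^iQ_i,\quad Q_i\in E .
$$
Then $Q_0=Q(b)$, the map in the statement is $F_N$, and
$\sum_{l\le i}F_lQ_{i-l}=0$ for every $i$.

As $B$ is nilpotent, the commuting derivations $\ad\xi_i(b)$ of $E$ are locally
nilpotent. The operator $\ad Q_0$ on $E$ is a combination of them with coefficients
which are polynomials in the left and right multiplications by the $\xi_i(b)$. Hence
it is locally nilpotent too. It follows that for any $u\in E$ and any $r$ we have
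$uQ_0^s\in Q_0^rE$ for large $s$. Now the equality
$F_iQ_0^{s+1}=-\sum_{l<i}F_lQ_{i-l}Q_0^s$ shows, by induction on $i$, that
$F_iQ_0^s=0$ for large $s$.
\end{proof}

Call the subalgebra $B$ \emph{split} if
$$
I_B^r\,q(\ad s)L=0
$$
for some $s\in B$, some $r\ge1$, and some nonzero $q\in\QQ[t]$ all of whose roots are
nonzero integers. In this case the generalized eigenspaces of $\ad s$ form a finite
$\ZZ$-grading of $L$. The zero component is $q(\ad s)L$. It contains $B$ and is
annihilated by $I_B^r$, and all components are $B$-submodules. In the same way, each
\emph{section} $X=I/J$, where $J\subseteq I$ are ideals of $L$, is graded; we denote
its zero component by $X_0^B$. The same terminology applies to $A$.

\begin{lemma}\label{l-both}
If both $A$ and $B$ are split, then $L$ is solvable.
\end{lemma}

\begin{proof}
We show by induction on $n+n'$ that a section $X$ with $I_A^nX_0^A=0$ and
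$I_B^{n'}X_0^B=0$ is solvable. If $n=0$ or $n'=0$, then $X$ has a finite $\ZZ$-grading
with trivial zero component. Reducing the grading modulo a large integer, we can apply
Kreknin's theorem.

Otherwise put $Z=I_A^{n-1}X_0^A$ and $Y=U(L)Z$. The section $X/Y$ is solvable by
induction. We have $AZ=0$ and $I_L=I_B+U(L)I_A$, so
$$
[L,Y]=I_LZ=I_BZ\subseteq I_BX .
$$
The projection of $X$ onto $X_0^B$ commutes with $B$. Therefore
$[L,Y]_0^B\subseteq I_BX_0^B$, and $[L,Y]$ is solvable by induction. Finally,
$Y/[L,Y]$ is abelian.
\end{proof}

The main part of the proof is the reduction to the split case.

\begin{lemma}\label{l-split}
If $L$ is not solvable, then there is a nonsolvable Lie algebra $L'=A'+B'$ over $\QQ$,
with $A'$ and $B'$ nilpotent of class at most $c$, in which $B'$ is split. If $A$ is
split, then $A'$ can be taken split as well.
\end{lemma}

\begin{proof}
We will pass to quotients, to direct powers, and to algebras $S\otimes L$, where $S$
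is a commutative $\QQ$-algebra with unit. These operations preserve the decomposition,
the bound on the classes, and the property of $A$ of being split. The first two also
preserve each relation $P\in\Ann F$, where $F$ is a commutator.

\smallskip
\emph{Step 1. Choice of a prime ideal.}
Among the nonsolvable quotients of $L$ choose one for which the tuple of ideals
$(\Ann\rho_1,\dots,\Ann\rho_c)$ is maximal, and call it $L$. The quotient of $L$ by
the centralizer of $L^{(d)}$ is not solvable. Hence for $n\le c$ and every $d$,
\begin{equation}\label{stable}
P\notin\Ann\rho_n\ \Longrightarrow\ y\,\rho_n\circ P(b)\ne0
\ \text{ for some $b\in B$ and some value $y$ of $\delta_d$}.
\end{equation}

If $\Delta_1=\xi_1$ has a power in $\Ann\rho_1$, then $B$ is split by Lemma
\ref{l-polar}, with $s=0$ and $q=1$. Otherwise let $m$ be the largest integer such
that no power of $\Delta_m$ lies in $\Ann\rho_m$. By Lemma \ref{l-identity} and (b),
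$m\le c$. Put $\rho=\rho_m$, $\fa=\Ann\rho$ and $\xi=(\xi_1,\dots,\xi_m)$. Fix a prime
ideal $\fp$ of $\QQ[\xi]$, minimal over $\fa$, such that $\Delta_m\notin\fp$.

\smallskip
\emph{Step 2. Identities.}
Consider the maps
$$
F_j=y_j\cdots y_1\rho(x_1,\dots,x_m),\qquad j\ge1,
$$
and let $\eta_i$ be the variable attached to $y_i$. Define finite sets of integral
linear forms in $\xi$ by
$$
\cL_1=\{-\xi_T\mid T\subseteq\{1,\dots,m\}\},\qquad
\cL_{j+1}=\{\ell-\ell'\mid\ell,\ell'\in\cL_j\} .
$$
They contain $0$ and increase with $j$. We claim that at a point of $\supp F_j$ with
$\Delta_m(\xi)\ne0$, each $\eta_i$ equals $\ell(\xi)$ for some $\ell\in\cL_j$.

For $j=1$ this holds because $\Delta_{m+1}$ vanishes on $\supp F_1$. Let $j>1$. For
$i<j$ the claim follows from (b) and induction. For $i=j$ write
$$
F_j=y_{j-1}\cdots y_1y_j\rho+\sum_{i<j}y_{j-1}\cdots[y_j,y_i]\cdots y_1\rho .
$$
By (a), our point lies in the support of one of the summands. If it is the first one,
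then $\eta_j$ is the value of a form from $\cL_1$. Otherwise, by (c) and induction,
$\eta_i+\eta_j$ is the value of a form from $\cL_{j-1}$ for some $i<j$, and so is
$\eta_i$. This proves the claim.

Choose a multiple $h\notin\fp$ of $\Delta_m$ which lies in all the other primes
minimal over $\fa$, and put
$$
Q_j(\xi,\eta)=h(\xi)\prod_{\ell\in\cL_j\setminus\fp}(\eta-\ell(\xi)) .
$$
If a point of $\supp F_j$ has $h(\xi)\ne0$, then $\xi$ is a zero of $\fa$ by (b), and
hence a zero of $\fp$. By the claim, $\eta_jQ_j(\xi,\eta_j)$ vanishes on $\supp F_j$.
Thus for some $N_j\ge1$,
\begin{equation}\label{ident}
\big(\eta_jQ_j(\xi,\eta_j)\big)^{N_j}\in\Ann F_j .
\end{equation}

\smallskip
\emph{Step 3. A module with weights.}
Enumerate $\QQ[\xi]\setminus\fp$ as $P_1,P_2,\dots$. By (\ref{stable}), there are
$b_i\in B$ and a value $y_i$ of $\delta_i$ with
$y_i\,\rho\circ(P_1\cdots P_i)(b_i)\ne0$. Replace $L$ by the algebra of sequences in
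$L$ modulo those which are eventually zero. The relations (\ref{ident}) and
$\fa\subseteq\Ann\rho$ persist. The classes $b$ of $(b_i)$ and $y_*$ of $(y_i)$ have
the following properties: $y_*\in L^{(d)}$ for all $d$, and
$y_*\rho\circ P(b)\ne0$ for all $P\notin\fp$. From now on this $b$ is fixed, and
$D=\ad b$.

The space $\Hom(L^{\otimes m},L)$ carries commuting actions of $\QQ[\xi]$, by
$F\mapsto F\circ P(b)$, and of $L$, on the values. Let $M$ be the localization at
$\fp$ of the submodule generated by $\rho$ under both actions. It is a module over
$$
\widetilde L=S\otimes L,\qquad S=(\QQ[\xi]/\fa)_\fp ,
$$
and $y_*\rho\ne0$ in $M$. The ring $S$ is local, with nilpotent maximal ideal. Let
$\alpha=(\alpha_1,\dots,\alpha_m)$ be the image of $\xi$ in its residue field, and let
$\Lambda=\sum\ZZ\alpha_i$. This is a free abelian group of finite rank.

Let $M_j$ be the $S$-span of the elements $y_i\cdots y_1\rho$ with $0\le i\le j$ and
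$y_1,\dots,y_i\in L$. Let $X_j$ be the annihilator of $M_j$ in $\widetilde L$. Then
\begin{equation}\label{cont}
X_{j+1}\subseteq X_j,\qquad[\widetilde L,X_{j+1}]\subseteq X_j,\qquad y_*\notin X_0 .
\end{equation}
Since $b\rho=(\xi_1+\dots+\xi_m)\rho$, we have $bM_j\subseteq M_j$, and so
$DX_j\subseteq X_j$. The element $h$ is invertible in $S$. Hence (\ref{ident}) shows
that $\widetilde L/X_j$ is annihilated by a product of operators $D-\ell(\xi)$ with
$\ell\in\cL_{j+1}$. We obtain a finite decomposition
$$
\widetilde L/X_j=\bigoplus_{\gamma\in\Lambda}(\widetilde L/X_j)_\gamma ,
$$
where $D-\tilde\gamma$ is nilpotent on the component of \emph{weight} $\gamma$, for any
lift $\tilde\gamma\in S$ of $\gamma$.

By (\ref{cont}), $\widehat L=\varprojlim\widetilde L/X_j$ is a Lie algebra acting
faithfully on $M$. The subspace
$\widehat L_\gamma=\varprojlim(\widetilde L/X_j)_\gamma$ maps onto each
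$(\widetilde L/X_j)_\gamma$. Weights add under commutation because $D$ is a
derivation. The image of $B$ lies in $\widehat L_0$ because $D$ is nilpotent on $B$.

We will use the following observation.
\begin{enumerate}
\item[$(*)$] Let $w:\widetilde L^n\to M$ be an $S$-multilinear map which factors through
$(\widetilde L/X_j)^n$ for some $j$. Suppose $w\circ P(b)=0$, where $P$ is a polynomial
over $S$ whose reduction modulo the maximal ideal does not vanish at
$(\gamma_1,\dots,\gamma_n)$. Then $w$ vanishes on
$\widehat L_{\gamma_1}\times\dots\times\widehat L_{\gamma_n}$.
\end{enumerate}
Indeed, on the tensor product over $S$ of the corresponding components of
$\widetilde L/X_j$, the operator $P(b)$ is a unit of $S$ plus a nilpotent operator.

\smallskip
\emph{Step 4. Uniform bounds.}
Put $\Gamma=\{\ell(\alpha)\mid\ell\in\cL_{4c+1}\}$. We show that for some $r\ge1$,
\begin{equation}\label{uniform}
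\widehat L_\gamma=0\ \text{ for }\gamma\notin\Gamma,\qquad I_B^r\widehat L_0=0 .
\end{equation}

Fix a total order on the group $\Lambda$. By Lemma \ref{l-identity}(2) and $(*)$, a
product of $2c+1$ elements of positive weights annihilates $M$, and the same is true
for negative weights. The element $\rho$ generates $M$ over $S$ and the Lie algebra
$\bigoplus_\gamma\widehat L_\gamma$. By the Poincar\'e--Birkhoff--Witt theorem, $M$ is
therefore spanned over $S$ by the elements
$$
y_i\cdots y_1z_n\cdots z_1\rho ,
$$
where $z_1,\dots,z_n\in\widehat L_0$, the elements $y_1,\dots,y_i$ are homogeneous,
and $i\le4c$. The number $n$ is not bounded. Put $j=i+1$ and consider the map
$$
w=y\,y_i\cdots y_1z_n\cdots z_1\rho .
$$
By the Leibniz rule, $w$ is a sum of maps obtained from $F_j$ by distributing the $z$'s
among $x_1,\dots,x_m$. Let $\eta$ and $\zeta_1,\dots,\zeta_n$ be the variables attached
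to $y$ and $z_1,\dots,z_n$. If a polynomial $P(\xi,\eta)$ $b$-annihilates $F_j$, then
by (a) and (c), $w$ is $b$-annihilated by
$$
\prod P(\xi_1+\zeta_{T_1},\dots,\xi_m+\zeta_{T_m},\eta) .
$$
The product is taken over all partitions of $\{1,\dots,n\}$ into possibly empty sets
$T_1,\dots,T_m$. Its value at $\xi=\alpha$, $\zeta=0$, $\eta=\gamma$ is a power of
$P(\alpha,\gamma)$. So by $(*)$, if $P(\alpha,\gamma)\ne0$, then $w=0$ for all
$y\in\widehat L_\gamma$.

For $\gamma\notin\Gamma$ we can take for $P$ the polynomial (\ref{ident}). Hence
$\widehat L_\gamma M=0$, which is the first assertion in (\ref{uniform}).

Next let $N=\max\{N_j\mid j\le4c+1\}$ and $b'\in B$. By (\ref{ident}) and Lemma
\ref{l-perturb}, a power of $Q_j$ $b$-annihilates the map obtained from $F_j$ on
replacing its last argument $y$ by $(\ad b')^Ny$. Moreover, $Q_j(\alpha,0)\ne0$. The
same argument, applied to this map with $\gamma=0$, shows that
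$(\ad b')^N\widehat L_0$ annihilates $M$, and so is zero. By Lemma \ref{l-polar}, the
second assertion in (\ref{uniform}) holds with $r=cN$.

\smallskip
\emph{Step 5. Construction of $L'$.}
The completion $\widehat L$ need not be a sum of two nilpotent subalgebras, so we use
another algebra. Let $K$ be the algebra of sequences $(y_n)$ in $\widetilde L$, taken
modulo those for which, for every $j$, almost all $y_n$ lie in $X_j$. By (\ref{cont}),
the latter sequences form an ideal, and the constant sequence $y_*$ is not among them.
So $K$ is not solvable. We have $K=A'+B_1$, where $A'$ and $B_1$ consist of the classes
of sequences in $S\otimes A$ and $S\otimes B$.

Let $K_\gamma$ consist of the classes of sequences such that $y_n+X_n$ has weight
$\gamma$ for all $n$. By (\ref{uniform}), $K=\bigoplus_{\gamma\in\Gamma}K_\gamma$. If
$y_n$ and $y_n'$ have weights $\gamma$ and $\gamma'$ modulo $X_n$, then $[y_n,y'_n]$
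has weight $\gamma+\gamma'$ modulo $X_{n-1}$. So this decomposition is a grading.
Clearly $B_1\subseteq K_0$. If $y_n+X_n$ has weight zero, then
$I_B^ry_n\subseteq X_{n-r}$ by (\ref{cont}) and (\ref{uniform}). Hence
$I_{B_1}^rK_0=0$.

Choose a homomorphism $\lambda:\Lambda\to\ZZ$ which does not vanish on any nonzero
element of $\Gamma$. Let $s$ be the derivation of $K$ acting on $K_\gamma$ as
$\lambda(\gamma)$, and put
$$
L'=\QQ s\ltimes K,\qquad B'=\QQ s+B_1 .
$$
Since $s$ commutes with $B_1$, the subalgebra $B'$ is nilpotent of class at most $c$.
The operator $\ad s$ is diagonalizable with finitely many eigenvalues, all of them
integers. Its kernel $\QQ s+K_0$ is annihilated by $I_{B'}^r$. Thus $B'$ is split.

Finally, suppose $A$ is split. Then $A'$ is split in $K$, by means of some element
$s'$. As $[A',L']\subseteq K$, the operator $\ad s'$ is algebraic on $L'$ with integer
eigenvalues. Also, $A'$ maps its generalized null space in $L'$ into its generalized
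null space in $K$. So $A'$ is split in $L'$.
\end{proof}

If $L$ were not solvable, we could apply Lemma \ref{l-split} twice, interchanging the
summands the second time, and contradict Lemma \ref{l-both}. So every Lie algebra over
$\QQ$ which is a sum of two nilpotent subalgebras is solvable.

Suppose now that Theorem \ref{th-1} fails for some $c$. Then for each $n$ there are a
Lie ring $L_n$, which is a sum of two subrings of class at most $c$, and a value $y_n$
of $\delta_n$ in $L_n$ with $n!\,y_n\ne0$. The ring $R=\prod L_n/\bigoplus L_n$ is also
a sum of two such subrings. The class of $(y_n)$ has infinite additive order and lies
in $R^{(d)}$ for every $d$. Hence $\QQ\otimes R$ is not solvable. This contradiction
proves Theorem \ref{th-1}.

\medskip
We pass to Theorem \ref{th-2}, whose proof is independent of the above. Now $L=A+B$ is
a Lie algebra over a commutative ring containing $1/2$, the subalgebra $A$ is abelian,
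and $B$ is nilpotent of class at most $c$. We write $\dl$ for the derived length, so
that $\dl B\le c$.

\begin{lemma}\label{l-abelian}\hfill
\begin{enumerate}
\item A subalgebra $H\supseteq B$ has the form $B+J$, where $J$ is an ideal of $L$.
\item If $I_B^nL\subseteq B$, then $\dl L\le n(c+1)+c$.
\item For $c\ge1$, the $B$-submodule $V=I_B^{2c^2}L$ satisfies $[V,V]\subseteq B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $H=B+(A\cap H)$. Since $A$ centralizes $A\cap H$, the ideal generated by
$A\cap H$ is $U(B)(A\cap H)$, and it lies in $H$.

(2) For $n=0$ we have $L=B$. For $n>0$ let $H=B+J$ be the normalizer of $B$. The
algebra $H/B$ is abelian, so $\dl J\le c+1$. As $I_B^{n-1}L\subseteq H$, induction
applies to $L/J$.

(3) Consider the $B$-module $\Hom(L,L/B)$, and let $\bar x=x+B$. The formula
$f(x)(y)=\overline{[x,y]}$ defines a homomorphism of $B$-modules
$f:L\to\Hom(L,L/B)$. For each $x\in L$ choose a decomposition $x=x_A+x_B$. Since $A$
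is abelian, $f(x_A)(y)=-y_B\bar x$. Let $u$ be a product of $c$ elements of $B$. Then
$ux_B=0$, whence
\begin{equation}\label{theta}
\overline{[ux,y]}=\big(uf(x_A)\big)(y)=\sum\pm\,u'\,(u''y)_B\,\bar x .
\end{equation}
Here $u'$ and $u''$ are products of complementary sets of factors of $u$, and the
elements $u'(u''y)_B$ of $U(B)$ do not depend on $x$.

Let $W\subseteq U(B)$ be the span of all such $u$, with the adjoint action of $B$. The
map
$$
\theta:W\otimes L\to\Hom(L,L/B),\qquad\theta(u\otimes y)(x)=\overline{[ux,y]},
$$
is a homomorphism of $B$-modules. Under the adjoint action, a product of at most $c+1$
elements of $B$ is annihilated by $I_B^{c^2}$, because $(c+1)(c-1)<c^2$. So
$I_B^{c^2}$ annihilates $W$, and by (\ref{theta}) it annihilates the image of $\theta$.

Iterating the equality $u\otimes by=b(u\otimes y)-[b,u]\otimes y$, we obtain
$$
W\otimes I_B^{2c^2}L\subseteq\sum_{i+j=2c^2}I_B^i\big((I_B^jW)\otimes L\big) .
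$$
The map $\theta$ vanishes on each summand. Thus $[I_B^cL,V]\subseteq B$, and it remains
to note that $V\subseteq I_B^cL$.
\end{proof}

The invertibility of $2$ is used only in the next lemma.

\begin{lemma}\label{l-pair}
Suppose that $L=B\oplus V$, where $[B,V]\subseteq V$ and $[V,V]\subseteq B$. Then the
center of $B$ annihilates $[[V,V],V]$.
\end{lemma}

\begin{proof}
For $x\in V$ choose $\varphi(x)\in B$ with $x+\varphi(x)\in A$. The two components of
the equality $[x+\varphi(x),y+\varphi(y)]=0$ are
$$
\varphi(x)y=\varphi(y)x,\qquad[x,y]=-[\varphi(x),\varphi(y)] .
$$
Let $z$ be central in $B$. Then
$\varphi(zx)y=\varphi(y)zx=z\varphi(y)x=z\varphi(x)y$, so $\varphi(zx)$ acts on $V$ as
$z\varphi(x)$. Hence for $x,y,v\in V$,
$$
[[zx,y],v]=z[[x,y],v]=[[x,zy],v] .
$$
On the other hand, $[zx,y]+[x,zy]=z[x,y]=0$. Therefore $2z[[x,y],v]=0$.
\end{proof}

We finish the proof of Theorem \ref{th-2} by induction on $c$. Let $d_{c-1}$ be a bound
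valid for class $c-1$, where $d_0=1$. Take $V$ from Lemma \ref{l-abelian}(3). Then
$H=B+V$ is a subalgebra, and $B\cap V$ is an ideal of $H$ of derived length at most
$c$. The quotient $\bar H=\bar B\oplus\bar V$ by this ideal satisfies the hypotheses of
Lemma \ref{l-pair}.

Put $V_1=[[\bar V,\bar V],\bar V]$. The subalgebra $\bar B+V_1$ is a sum of an abelian
subalgebra and $\bar B$, and the center of $\bar B$ is central in it. So its derived
length is at most $d_{c-1}+1$. It contains the ideal $V_1+[V_1,\bar V]$ of $\bar H$.
Modulo this ideal, $\bar V+[\bar V,\bar V]$ is a nilpotent ideal of class at most $2$,
and the quotient by it is an image of $B$. Altogether, $\dl H\le d_{c-1}+2c+3$.

Finally, write $H=B+J$ by Lemma \ref{l-abelian}(1), and apply Lemma \ref{l-abelian}(2)
to $L/J$ with $n=2c^2$. This gives
$$
\dl L\le d_{c-1}+2c+3+2c^2(c+1)+c\le d_{c-1}+10c^3 .
$$
Hence $\dl L\le1+10c^4\le11c^4$, and Theorem \ref{th-2} is proved.

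\begin{remark}
Theorem \ref{th-1} has a consequence for groups: if a torsion-free nilpotent group $G$
is a product of two subgroups $G_1$, $G_2$ of class at most $c$, then its derived length
is at most $d(c)$. Indeed, let $L$ be the Lie algebra of the Malcev completion of $G$,
and let $A$, $B$ be the subalgebras spanned by $\log G_1$, $\log G_2$. It suffices to
check that $L=A+B$. If $z=g_1g_2$ is central in $G$, then $g_1$ and $g_2$ commute, so
$\log z\in A+B$. Such elements $\log z$ span the center of $L$, and we conclude by
induction on the class of $G$.

For arbitrary groups the analogue of Kegel's question has a negative answer. Li,
Nasybullov and Gong \cite{LNG} have recently constructed a skew brace with nilpotent
multiplicative group and nonsolvable additive group. The semidirect product of these
two groups is a nonsolvable product of two nilpotent subgroups.
\end{remark}

We end with what has not been proved. The best possible form of Theorem \ref{th-1}
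would say that $e(c)$ can be taken to be a power of $2$, so that Kegel's question has a
positive answer in every characteristic other than $2$. This holds in finite dimension
by \cite{Pa}, and for an abelian summand by Theorem \ref{th-2}. For two nonabelian
summands of infinite dimension, our argument leaves out finitely many odd primes for
each $c$. It uses characteristic zero in Lemma \ref{l-polar} and in ordering the
weights, and it gives no explicit values of $d(c)$ and $e(c)$. We also do not know
whether $d(c)$ can be taken linear in $c$, as is expected in \cite{Bu} for
finite-dimensional algebras of characteristic zero.

\renewcommand{\refname}{Literature cited}

\end{document}
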